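\documentclass{amsart}
\usepackage{amssymb}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{question}[theorem]{Question}
\numberwithin{equation}{section}
\newcommand{\CC}{{\mathbb C}}
\newcommand{\PP}{{\mathbb P}}
\newcommand{\QQ}{{\mathbb Q}}
\newcommand{\ZZ}{{\mathbb Z}}
\DeclareMathOperator{\Hilb}{Hilb}
\DeclareMathOperator{\ord}{ord}

\title{General forms and powersum varieties of general type}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
The shortest presentations of a general form of degree $d$ in $m$ variables as a sum of powers of linear forms are parametrized by a variety of sums of powers. The known examples of positive dimension are rational, Fano, K3 or holomorphic symplectic. We prove that every component of this variety is of general type whenever $1/d+1/m<1/2$. Together with earlier work, this decides whether the variety is of general type for every pair $(m,d)$ other than $(4,4)$. The proof shows that the natural volume form on the space of presentations vanishes along every divisor at infinity.
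\end{abstract}

\maketitle

\section{Introduction}\label{intro}

A form $F\in R_d=\CC[y_1,\ldots,y_m]_d$ is a sum of $d$-th powers of linear forms, and the least number $r$ of summands is its rank. A shortest presentation is seldom unique. The set of all of them has been studied since Sylvester and Hilbert, and is compactified as follows.

\begin{definition}
The variety of sums of powers $VSP(F,r)$ is the closure in $\Hilb_r(\PP(R_1))$ of the set of $\{[l_1],\ldots,[l_r]\}$ such that $F$ lies in the span of $l_1^d,\ldots,l_r^d$.
\end{definition}

Let $F$ be general. Its rank is given by the theorem of Alexander and Hirschowitz \cite{AH}, and $VSP(F,r)$ has dimension $rm-\binom{m+d-1}{d}$. Galuppi and Mella \cite{GM} determined when it is a single point. In positive dimension its birational type has been known only in the cases below; see \cite{RS,MM} for the classical ones.

\begin{center}
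\renewcommand{\arraystretch}{1.2}
\begin{tabular}{|c|c|l|l|}
\hline
$(m,d)$ & $r$ & $VSP(F,r)$ & Reference\\ \hline
$(2,2k)$ & $k+1$ & $\PP^1$ & classical\\ \hline
$(m,2)$ & $m$ & rational & \cite{MM}\\ \hline
$(3,3)$ & $4$ & $\PP^2$ & classical\\ \hline
$(3,4)$ & $6$ & Fano threefold $V_{22}$ & \cite{Mu1}\\ \hline
$(5,3)$ & $8$ & Fano fivefold & \cite{RS}\\ \hline
$(3,6)$ & $10$ & K3 surface & \cite{Mu2}\\ \hline
$(6,3)$ & $10$ & holomorphic symplectic fourfold & \cite{IR}\\ \hline
\end{tabular}
\end{center}

There are also descriptions for special forms, for instance \cite{GRV,BS}. G.~Kapustka, M.~Kapustka, Ranestad, Schenck, Stillman and Yuan \cite{K+} treat the Betti strata of quaternary quartics. They find a quartic K3 surface in rank $9$, and they ask which varieties arise for a general quartic. In arbitrary degree and dimension, the closest earlier work is that of Massarenti and Mella \cite{MM}. They prove rational connectedness in infinitely many cases in which the number of summands is allowed to exceed the rank, and in the arXiv version they suggest that this is the general pattern.

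Our main result is that for shortest presentations the general pattern is the opposite one.

\begin{theorem}\label{main}
Let $F$ be a general form of degree $d$ in $m$ variables, and let $r$ be its rank. If
\[
\frac1d+\frac1m<\frac12,
\]
then every irreducible component of $VSP(F,r)$ is of general type.
\end{theorem}

A point counts as a variety of general type, so the content of the theorem lies in positive dimension. There it shows that no component is uniruled. In particular, no component can be parametrized by rational functions. Computing dimensions gives the following instances.

\begin{corollary}
For a general form $F$, the components of $VSP(F,r)$ are
\begin{enumerate}
\item surfaces of general type, if $m=3$ and $d=9,12,15,\ldots$;
\item threefolds, surfaces or curves of general type, if $m=4$, $d\ge 8$ and $d\equiv 0,2$ or $4 \pmod 8$, respectively;
\item fivefolds of general type, if $m=5$ and $d=4$;
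\item varieties of general type of dimension $2k$, if $d=3$ and $m=3k\geq 9$.
\end{enumerate}
\end{corollary}

Case (3) is one of the three exceptional fivefolds singled out by Ranestad and Schreyer in \cite[0.7]{RS}.

The hypothesis of Theorem \ref{main} is the condition for the regular tiling with Schl\"afli symbol $\{d,m\}$ to be hyperbolic. The spherical pairs give points or the varieties in the first five rows of the table. The Euclidean pairs are $(3,6)$, $(6,3)$ and $(4,4)$, and the first two give the last two rows. Hence:

\begin{corollary}
Let $m,d\ge2$ and $(m,d)\neq(4,4)$. Suppose that $F$ is general and $\dim VSP(F,r)>0$. Then the components of $VSP(F,r)$ are of general type if and only if $1/d+1/m<1/2$.
\end{corollary}

The quaternary quartic of \cite{K+} thus lies exactly on the border. We make no claim about it here.

The known examples were mostly found through syzygies of apolar ideals, which are hard to control when $r$ is large. We do not use them, nor the geometry of the Hilbert scheme. The equation $l_1^d+\cdots+l_r^d=F$ defines a smooth affine complete intersection, which carries a volume form. We show that this form vanishes along each divisor at infinity, without classifying these divisors. Some of the $l_i$ have a pole along such a divisor. A small pole forces ramification, which accounts for the inequality $m(1/2-1/d)>1$. Large poles are controlled by minors of the Jacobian matrix of the equation.

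Several ideas come from elsewhere, though we prove what we need. The norm on differential forms in Section \ref{prelim} is a case of Temkin's K\"ahler seminorm \cite{Te}. Section \ref{small} is a version of the Reid--Tai computation \cite{Tai}. In Section \ref{large}, leading monomials are used as in Okounkov's work \cite{Ok}, and the averaging is that of Han's entropy inequality \cite{Han}. The comparison of log discrepancies with orders of vanishing of evaluation determinants is also the subject of Berman's Gibbs stability, see \cite{Be,FO}.

The theorem leaves the finer geometry open. Irreducibility was already asked about in \cite[0.5]{RS}.

\begin{question}
In the range of Theorem \ref{main}, is $VSP(F,r)$ irreducible when its dimension is positive? What is its canonical model?
\end{question}

\subsection{Organization of the paper}
\begin{enumerate}
\item In Section \ref{prelim} we reduce Theorem \ref{main} to an estimate along one divisor.
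\item In Section \ref{small} we estimate the contribution of the summands with a small pole.
\item In Section \ref{large} we attach a table of real numbers to the remaining summands, and find linear inequalities that it satisfies.
\item In Section \ref{tables} we bound the sum of the entries of such a table.
\item In Section \ref{proof} we prove Theorem \ref{main}.
\end{enumerate}

\subsection{Notation}\label{notation}
We work over $\CC$. We put $V=R_1$ and $N=\binom{m+d-1}{d}$, and $r$ is the rank of a general form. From now on we assume
\begin{equation}\label{H}
1/d+1/m<1/2\qquad\text{and}\qquad rm>N .
\end{equation}
In this range the Alexander--Hirschowitz theorem says that $r=\lceil N/m\rceil$, with the single exception $(m,d)=(5,4)$, where $N=70$ and $r=15$. We set
\[
\delta=d+\tfrac14 .
\]

Let $x_1,\ldots,x_m$ be linear coordinates on $V$, and let $l_{it}=x_t(l_i)$ be the resulting coordinates on $V^r$. We order monomials of a fixed degree by comparing the exponents of $x_m$ first, then those of $x_{m-1}$, and so on. The monomials of degree $d-1$ are
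\[
\beta_1=x_1^{d-1}<\beta_2=x_1^{d-2}x_2<\cdots .
\]
Those in $x_1,\ldots,x_t$ are the first $n_t=\binom{t+d-2}{d-1}$ of them, and we put $n_0=0$. We write $t_i$ for the largest index of a variable in $\beta_i$. Thus $t_i=t$ exactly when $n_{t-1}<i\le n_t$.

A \emph{table} is a real matrix $p=(p(i,t))$ with $m$ columns. It is \emph{decreasing} if its entries weakly decrease in both $i$ and $t$. For a monomial $\beta=\prod x_t^{k_t}$ we put $\beta\cdot p(i)=\sum_t k_t\,p(i,t)$.

\section{Preliminaries}\label{prelim}

\subsection{The volume form}
The map
\[
\varphi:V^r\to R_d,\qquad (l_1,\ldots,l_r)\mapsto l_1^d+\cdots+l_r^d
\]
is dominant. It is invariant under the group $\Gamma=\mu_d^r\rtimes\mathfrak S_r$, which permutes the $l_i$ and multiplies them by $d$-th roots of unity. Choose a dense affine open set $B\subset R_d$ that consists of forms of rank $r$ and over which $\varphi$ is smooth. Put $Y=\varphi^{-1}(B)/\Gamma$.

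\begin{lemma}\label{model}
The group $\Gamma$ acts freely on $\varphi^{-1}(B)$, so $Y$ is a smooth affine variety, smooth over $B$. For $F\in B$, the components of the fibre $Y_F$ are birational to those of $VSP(F,r)$.
\end{lemma}

\begin{proof}
In a shortest presentation the powers $l_i^d$ are linearly independent, since otherwise one of them could be eliminated. So the $l_i$ are nonzero and pairwise nonproportional, which shows that the action is free. It also shows that $F$ and the points $[l_i]$ determine the forms $l_i^d$. Hence $Y_F\to \Hilb_r(\PP(V))$ is an injective morphism. In an expression $F=\sum_{i=1}^r\lambda_il_i^d$ the $\lambda_i$ can be absorbed in the $l_i$, so the image is dense in $VSP(F,r)$.
\end{proof}

Let $\Omega=\bigwedge_{i,t}dl_{it}$. The form $\Omega^{\otimes 2d}$ is $\Gamma$-invariant, so it descends to a nowhere vanishing pluricanonical form on $Y$. Choose a smooth variety $\overline Y\supset Y$, projective over $B$, such that $D=\overline Y\setminus Y$ is a divisor. For a component $E$ of $D$ put
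\[
A(E)=1+\frac{1}{2d}\ord_E\big(\Omega^{\otimes 2d}\big).
\]

\begin{lemma}\label{reduction}
If $A(E)>1$ for every component $E$ of $D$, then the components of $VSP(F,r)$ are of general type for general $F$.
\end{lemma}

\begin{proof}
After shrinking $B$ we may assume that $\overline Y\to B$ is smooth and that $Y$ is dense in each fibre. Let $Z$ be a component of a fibre. Then
\[
K_Z=K_{\overline Y}|_Z\sim_{\QQ}\sum_E(A(E)-1)E|_Z\ \ge\ \varepsilon D|_Z
\]
for some $\varepsilon>0$. The variety $Z\setminus D$ is affine, and generators of its coordinate ring are sections of a multiple of $D|_Z$. Therefore $D|_Z$ is big, and so is $K_Z$.
\end{proof}

\subsection{A divisor at infinity}
Fix a component $E$ of $D$. Let $K=\CC(V^r)$, a Galois extension of $\CC(Y)$ with group $\Gamma$. Extend $\ord_E$ to a valuation $v:K^*\to\QQ$, and put $|f|=\exp(-v(f))$. Since $E$ maps to $B$, the coefficients of $\sum l_i^d$ are regular along $E$. That is,
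\begin{equation}\label{integral}
\Big|\sum_{i=1}^r\gamma(l_i)\Big|\le1\qquad\text{for every monomial $\gamma$ of degree $d$.}
\end{equation}
Let $\nu_i=\max_t\log|l_{it}|$. A linear change of the coordinates $x_t$ does not affect $\nu_i$ or \eqref{integral}, and it multiplies $\Omega$ by a constant. We choose general coordinates, so that
\[
\log|l_{it}|=\nu_i\qquad\text{for all }i,t.
\]
At least one $\nu_i$ is positive. Otherwise $v$ would be nonnegative on the coordinate ring of $Y$, and its centre would meet $Y$.

Let $z_1,\ldots,z_{rm}$ be local parameters at a general point of $E$, with $E=\{z_1=0\}$. Then
\[
dz_1/z_1,\ dz_2,\ \ldots,\ dz_{rm}
\]
is a basis of the $K$-vector space $\Omega^1_{K/\CC}$. For a differential form $\alpha$ of any degree, let $\|\alpha\|$ be the largest absolute value of its coefficients with respect to this basis. Then
\begin{equation}\label{norm}
\log\|\Omega\|=-A(E),\qquad \|\alpha\wedge\alpha'\|\le\|\alpha\|\,\|\alpha'\|,\qquad \|df\|\le|f|\quad(f\in K).
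\end{equation}
Only the last statement needs comment. The valuation $v$ corresponds to a divisor $E'$ on the normalization of $\overline Y$ in $K$. At a general point of $E'$, the covering is analytically given by extracting a root of $z_1$. So our basis generates the module of forms with a logarithmic pole along $E'$, and $df/f$ is such a form.

For disjoint sets $S,S'$ of the coordinates $l_{it}$ we define
\[
h(S)=\log\Big\|\bigwedge_{z\in S}dz\Big\|,\qquad h(S'\mid S)=h(S\cup S')-h(S).
\]
Consider the quotient of $\Omega^1_{K/\CC}$ by the span of the $dz$ with $z\in S$. Give it the quotient norm, and denote this norm, also on exterior powers, by $\|\cdot\|_S$. A subspace has an orthonormal basis that extends to one of the whole space, because the valuation is discrete. It follows that
\[
h(S'\mid S)=\log\Big\|\bigwedge_{z\in S'}dz\Big\|_S .
\]
In particular,
\begin{equation}\label{submod}
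h(S'\mid S)\ \text{ weakly decreases when $S$ is enlarged.}
\end{equation}

\begin{definition}
The summand $l_i$ is \emph{large} if $d\nu_i\ge1$, and \emph{small} otherwise. We write $S_{\rm la}$ and $S_{\rm sm}$ for the sets of coordinates of the large and the small summands.
\end{definition}

By \eqref{norm},
\begin{equation}\label{split}
-A(E)=h(S_{\rm sm})+h(S_{\rm la}\mid S_{\rm sm}).
\end{equation}
We estimate the two terms separately.

\section{Small summands and ramification}\label{small}

\begin{proposition}\label{smallprop}
We have $h(S_{\rm sm})\le0$. If some small summand has $\nu_i>0$, then $h(S_{\rm sm})\le -m(1/2-1/d)$.
\end{proposition}

\begin{proof}
The inertia group of $v$ in $\Gamma$ is cyclic. It has a generator $g$ such that $g(f)/f$ has residue $\exp(2\pi\sqrt{-1}\,v(f))$ for every $f\in K^*$. So an eigenvector of $g$ with eigenvalue $\exp(2\pi\sqrt{-1}\,\theta)$ has valuation congruent to $\theta$ modulo $\ZZ$.

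The element $g$ permutes the summands up to $d$-th roots of unity, and it preserves $v$. Let $O$ be a cycle of this permutation, of length $k$. The $\nu_i$ with $i\in O$ have a common value $\nu_O$. Fix $t$. The function $\prod_{i\in O}l_{it}^d$ is fixed by $g$, so
\begin{equation}\label{integer}
kd\nu_O\in\ZZ .
\end{equation}

On the $\CC$-span of the $l_{it}$ with $i\in O$, the characteristic polynomial of $g$ is $X^k-\eta$ for a root of unity $\eta$. Let $f_1,\ldots,f_k$ be a basis of eigenvectors. Their valuations are at least $-\nu_O$, are pairwise distinct, and differ by multiples of $1/k$. Therefore
\[
\sum_j v(f_j)\ge -k\nu_O+\frac{0+1+\cdots+(k-1)}{k}=-k\nu_O+\frac{k-1}{2}.
\]
The form $\bigwedge_{i\in O}dl_{it}$ is a constant multiple of $\bigwedge_j df_j$. Applying \eqref{norm} for all $t$ and all cycles of small summands gives
\[
h(S_{\rm sm})\le -m\sum_O\Big(\frac{k-1}{2}-k\nu_O\Big).
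\]
If $\nu_O\le0$, the term in parentheses is nonnegative. If $0<d\nu_O<1$, then \eqref{integer} gives $1\le kd\nu_O\le k-1$. The term is then at least $(k-1)(1/2-1/d)\ge 1/2-1/d$.
\end{proof}

\section{Large summands and minors of the Jacobian matrix}\label{large}

Suppose that the large summands are $l_1,\ldots,l_s$, with $s\ge1$. Put
\[
\nu=\frac{\nu_1+\cdots+\nu_s}{s}\ \ge\ \frac1d .
\]

\begin{proposition}\label{largeprop}
There is a decreasing $s\times m$ table $p$ with $p(1,1)\le\nu$ and
\[
\sum_{i,t}p(i,t)=h(S_{\rm la}\mid S_{\rm sm}),
\]
such that for all $t$ and all integers $a$ with $1\le a\le\min(s,n_t)$,
\begin{equation}\label{constraint}
\sum_{i=1}^a p(s+1-i,t)+(d-1)\nu+\sum_{i=2}^a\beta_i\cdot p(i)\le0 .
\end{equation}
\end{proposition}

We order the coordinates of the large summands column by column:
\[
l_{11}\prec l_{21}\prec\cdots\prec l_{s1}\prec l_{12}\prec\cdots\prec l_{sm}.
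\]
Let $S(i,t)$ consist of $S_{\rm sm}$ and the coordinates that precede $l_{it}$. Define
\[
q(i,t)=h(l_{it}\mid S(i,t)).
\]
The entries of $q$ add up to $h(S_{\rm la}\mid S_{\rm sm})$. For a set $I\subset\{1,\ldots,s\}$ with $a\le n_m$ elements, consider the minor
\[
\Delta_I=\det\big(\beta_j(l_i)\big)_{i\in I,\ 1\le j\le a},
\]
which is a nonzero polynomial. We bound such minors from both sides.

\begin{lemma}\label{upper}
If $a\le \min(s,n_t)$ and $I=\{s-a+1,\ldots,s\}$, then
\[
\log|\Delta_I|\le-\sum_{i\in I}q(i,t).
\]
\end{lemma}

\begin{proof}
For $j\le a$ put $G_j=\sum_{i=1}^r(x_t\beta_j)(l_i)$. By \eqref{integral} and \eqref{norm} we have $\|dG_j\|\le1$. Since $\beta_j$ involves only $x_1,\ldots,x_t$, each variable of $G_j$ either lies in $S=S(s-a+1,t)$ or is one of the $l_{it}$ with $i\in I$. Modulo the differentials of the elements of $S$ we therefore have
\[
dG_j\equiv(1+\deg_{x_t}\beta_j)\sum_{i\in I}\beta_j(l_i)\,dl_{it}.
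\]
Taking the wedge product over $j$ gives
$|\Delta_I|\cdot\|\bigwedge_{i\in I}dl_{it}\|_S\le1$.
The logarithm of the second factor is $\sum_{i\in I}q(i,t)$.
\end{proof}

\begin{lemma}\label{lower}
If $a\le\min(s,n_m)$ and $I=\{1,\ldots,a\}$, then
\[
\log|\Delta_I|\ge(d-1)\nu_1+\sum_{i=2}^a\beta_i\cdot q(i).
\]
\end{lemma}

\begin{proof}
Let $G$ be a polynomial in $l_{it}$ and the elements of $S=S(i,t)$. Then
\[
|G|\ge\|dG\|\ge\|dG\|_S=|\partial G/\partial l_{it}|\,\exp q(i,t).
\]
Suppose that $G$ has degree $k$ in $l_{it}$, with leading coefficient $c$. Applying this inequality $k$ times gives
\begin{equation}\label{lead}
\log|G|\ge\log|c|+k\,q(i,t).
\end{equation}

Order the monomials in the $l_{it}$ lexicographically, comparing first the exponents of the last variable for $\prec$. The terms of $\Delta_I$ are the distinct monomials $\pm\prod_i\beta_{\pi(i)}(l_i)$, for $\pi\in\mathfrak S_a$. We claim that the largest is $\prod_i\beta_i(l_i)$. Indeed, suppose that $i<i'$ and $\pi(i)>\pi(i')$. Let $x_t$ be the last variable in which $\beta_{\pi(i)}$ and $\beta_{\pi(i')}$ differ. Exchanging these two monomials raises the exponent of $l_{i't}$ and changes the exponent of no later variable. So it gives a larger term.

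Now apply \eqref{lead} to $\Delta_I$, then to its leading coefficient, and so on, through all the variables except $l_{11}$, starting with the last. The exponents that occur are those of $\prod_{i\ge2}\beta_i(l_i)$. The final coefficient is $\pm l_{11}^{d-1}$, and $\log|l_{11}|=\nu_1$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{largeprop}]
The table $q$ depends on the numbering of the large summands and of the coordinates $x_t$. Let $p$ be its average over all $s!\,m!$ numberings. The entries of $p$ have the required sum, and $p(1,1)\le\nu$ by \eqref{norm}.

We show that $p$ is decreasing. By \eqref{submod},
\[
q(i+1,t)\le h(l_{i+1,t}\mid S(i,t)).
\]
The right side is $q(i,t)$ for the numbering in which the summands $i$ and $i+1$ are exchanged. Hence $p(i+1,t)\le p(i,t)$. Similarly, remove the coordinates $l_{1t},\ldots,l_{st}$ from $S(i,t+1)$. By \eqref{submod}, $q(i,t+1)$ is at most the value of $q(i,t)$ for the numbering in which $x_t$ and $x_{t+1}$ are exchanged. Hence $p(i,t+1)\le p(i,t)$.

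Finally, Lemmas \ref{upper} and \ref{lower} hold for every numbering. Fix the numbering of the $x_t$. As the numbering of the summands varies, the first $a$ and the last $a$ summands both run through all $a$-element subsets equally often. So the left sides of the two lemmas have the same average. Comparing the averages of the right sides gives \eqref{constraint}.
\end{proof}

\section{An inequality for decreasing tables}\label{tables}

This section is elementary. It is where the size of $r$ is used.

\begin{proposition}\label{tableprop}
Let $1\le s\le r$ and $\nu>0$. Let $p$ be a decreasing $s\times m$ table with $p(1,1)\le\nu$ that satisfies all the inequalities \eqref{constraint}. Then
\[
\sum_{i,t}p(i,t)\le-\delta\nu .
\]
\end{proposition}

We will add one inequality \eqref{constraint} for each column, choosing their lengths so that the coefficients of the sum add up to $sm+\delta$. We first make this choice.

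\subsection{The choice of weights}
For a real number $a\in[1,n_m]$, let $w_i$ be the length of $[i-1,i]\cap[0,a]$. Put
\[
\tau=t_{\lceil a\rceil},\qquad b_t=\sum_{i:\,t_i=t}w_i,\qquad
M(a)=d\sum_{t}(m-t+1)\,b_t=d\sum_{t=1}^m\min(a,n_t).
\]
The function $M$ is continuous and increasing, and $M(1)=dm$. We have $\sum_tb_t=a$, and $b_t=n_t-n_{t-1}$ for $t<\tau$. For $1\le t<\tau$ define
\[
c_t=(d-2)(m-t+1)\,b_t-2t\,b_{t+1},\qquad C_t=c_1+\cdots+c_t .
\]

\begin{lemma}\label{weights}
Suppose $s\le r$ and $sm+\delta>dm$. Then $M(a)=sm+\delta$ for some $a\in(1,n_m]$. For this $a$ we have $C_t\ge\delta$ for all $1\le t<\tau$, except when $(m,d)=(5,4)$ and $s\ge13$. In the exceptional case,
\[
\tau=3,\qquad \lceil a\rceil=5,\qquad 6b_3>\tfrac14,\qquad C_1=4,\qquad C_2\ge\delta .
\]
\end{lemma}

\begin{proof}
We begin with two formulas. Since $\sum_{t\le u}n_t=n_u(u+d-1)/d$, we have $M(n_u)=\psi(u)$, where
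\[
\psi(u)=\frac{u(u+1)\cdots(u+d-2)}{(d-1)!}\,\big(dm-(d-1)(u-1)\big).
\]
The last factor is at least $u+d-1$ for $u\le m$. Taking the logarithmic derivative shows that $\psi$ is increasing on the real interval $[1,m]$.

Next, put $n'_u=n_u-n_{u-1}=\binom{u+d-3}{d-2}$. Then
\[
u\,n'_{u+1}=(u+d-2)\,n'_u,\qquad \sum_{u\le t}u\,n'_u=n_t\,\frac{(d-1)t+1}{d}.
\]
Using $b_{u+1}\le n'_{u+1}$, we get for $t<\tau$
\begin{equation}\label{Ct}
C_t\ge\sum_{u\le t}\big((d-2)(m-1)-du\big)\,n'_u=n_t\,(d-1)(\sigma-t),
\end{equation}
where
\[
\sigma=m-1-\frac{m}{d-1}.
\]

\smallskip\noindent\textbf{Case $(m-3)(d-2)>4$.}
Here $(d-1)(\sigma-1)=(m-3)(d-2)+d-4\ge d+1$, so $\sigma>2$. We claim that the right side of \eqref{Ct} is at least $d+1$ for all integers $1\le t<\sigma$. For $t=1$ we have just seen this. For $t=2$ we have $n_2=d$ and $(d-1)(\sigma-2)\ge2$. For $t\ge3$ we have $n_t>d$, and $(d-1)(\sigma-t)$ is a positive integer.

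It therefore suffices to prove
\begin{equation}\label{enough}
\psi(\lceil\sigma\rceil)\ge rm+\delta ,
\end{equation}
for then $a$ exists and $\tau\le\lceil\sigma\rceil$. As $rm\le N+m-1$, the inequality $\psi(\sigma)\ge N+m+d$ implies \eqref{enough}.

Let $d=3$. Then $m\ge8$, and $m=8$ is excluded by \eqref{H}, since there $N=120$. For $m=9$ we have $\lceil\sigma\rceil=4$, $\psi(4)=210$ and $rm=171$. For $m\ge10$,
\[
\psi(\sigma)-N=\frac{m(m+2)(m-8)}{12}\ge m+3 .
\]

Let $d\ge4$. We have $dm-(d-1)(\sigma-1)=2(m+d-1)$, so
\[
\frac{\psi(\sigma)}{N}=2d\prod_{j=0}^{d-2}\frac{\sigma+j}{m+j}
=2d\,\frac{m-1}{m+d-2}\prod_{j=0}^{d-2}\Big(1-\frac{m}{(d-1)(m-1+j)}\Big).
\]
The factors with $j\ge1$ are at least $1-1/(d-1)$. Hence $\psi(\sigma)/N\ge\kappa_d\,\rho(m,d)$, where
\[
\kappa_d=\frac{2d}{d-1}\Big(1-\frac1{d-1}\Big)^{d-2}>\frac{2}{e},\qquad
\rho(m,d)=\frac{md-2m-d+1}{m+d-2}.
\]
The function $\rho$ increases in each variable. Every pair under consideration is, coordinatewise, at least one of $(6,4)$, $(5,5)$, $(4,7)$. For $d=4$, $d=5$ and $d\ge6$, the product $\kappa_d\,\rho$ is therefore at least
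\[
\frac{32}{27}\cdot\frac98,\qquad \frac{135}{128}\cdot\frac{11}{8},\qquad \frac2e\cdot\frac{14}{9},
\]
respectively. (For $d=6$ use $\rho(5,6)=5/3$.) All three numbers exceed $11/10$. On the other hand $(m+d)/N$ decreases in each variable, and it is less than $1/10$ at the three pairs above. This proves \eqref{enough}.

\smallskip
The remaining pairs with $1/d+1/m<1/2$ are those with $m=3$, and $(4,5)$, $(4,6)$, $(7,3)$, $(5,4)$. For the first three of these four pairs $m$ divides $N$, so they are excluded by \eqref{H}.

\smallskip\noindent\textbf{Case $m=3$.}
Here $d\ge7$ and
\[
3s+\delta\le \tfrac12(d+1)(d+2)+2+\delta\le d\,(d/2+3)<d(2d+1)=\psi(2).
\]
So $a$ exists, $\tau=2$, and $d(3+2b_2)=3s+\delta$. This gives $2b_2\le d/2$, and hence $C_1=3(d-2)-2b_2\ge 5d/2-6\ge\delta$.

\smallskip\noindent\textbf{Case $(m,d)=(5,4)$.}
Here $n_2=4$, and the equation for $a$ is
\[
20+16b_2+12b_3+\cdots=5s+17/4 .
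\]
If $s\le12$, then $\tau=2$ and $b_2\le177/64$, so $C_1=10-2b_2>17/4$. If $s=13,14$ or $15$, then $b_2=3$ and $12b_3=5/4$, $25/4$ or $45/4$. So $4<a<5$, $C_1=4$ and $C_2=28-4b_3$.
\end{proof}

\subsection{Proof of Proposition \ref{tableprop}}
Suppose first that $sm+\delta\le dm$. By \eqref{constraint} with $a=1$, each entry of the last row is at most $-(d-1)\nu$. All other entries are at most $\nu$. So the sum of the entries is at most $-m(d-s)\nu\le-\delta\nu$.

Otherwise, take $a$ as in Lemma \ref{weights}; then $\tau\ge2$. Put
\[
c_\tau=(d-2)(m-\tau+1)\,b_\tau-m(s-2a).
\]
Since $\sum_tb_t=a$, we have
\begin{equation}\label{total}
C_{\tau-1}+c_\tau=M(a)-sm=\delta .
\end{equation}
In all cases $C_{\tau-1}\ge\delta$, so $c_\tau\le0$, and hence $2a\le s$.

For each $t$ take the inequality \eqref{constraint} of length $\min(a,n_t)$. If this length is not an integer, take the corresponding convex combination of the inequalities for the two neighbouring integers. The entries of the first row do not occur in these inequalities, because $s+1-\lceil a\rceil>a>1$. We may therefore replace each entry of the first row by $\nu$. The table remains decreasing, the sum of its entries does not go down, and now $(d-1)\nu=\beta_1\cdot p(1)$. Adding over $t$ gives
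\[
\Phi:=\sum_i w_i\sum_{t\ge t_i}\big(p(s+1-i,t)+\beta_i\cdot p(i)\big)\le0 .
\]
It suffices to show that $\Phi-\sum p(i,t)\ge\delta\nu$.

Write $\beta_i=x_{t_i}\beta_i'$. Then $\beta_i\cdot p(i)\ge p(i,t)+\beta'_i\cdot p(i)$ for $t\ge t_i$. Consequently
\[
\Phi-\sum_{i,t}p(i,t)\ge P-Q_1-Q_2,
\]
where
\begin{align*}
P&=\sum_iw_i\,(m-t_i+1)\,\beta_i'\cdot p(i),\\
Q_1&=\sum_iw_i\sum_{t<t_i}\big(p(i,t)+p(s+1-i,t)\big),\\
Q_2&=\sum_{i=1}^s(1-w_i-w_{s+1-i})\sum_{t=1}^mp(i,t).
\end{align*}
For $t\le\tau$ let $i_t=\min(n_t,\lceil a\rceil)$, and let $\pi_t$ be the mean of $p(i_t,1),\ldots,p(i_t,t)$. Since $p$ is decreasing,
\[
\nu=\pi_1\ge\pi_2\ge\cdots\ge\pi_\tau .
\]
We estimate $P$, $Q_1$ and $Q_2$ in terms of the $\pi_t$.

\smallskip\noindent\emph{The sum $P$.}
For the indices $i$ with $t_i=t$, the $\beta_i'$ run in increasing order through the monomials of degree $d-2$ in $x_1,\ldots,x_t$. Consider an initial segment of this list. If one of its members has a larger exponent at $x_{u+1}$ than at $x_u$, then exchanging these two exponents gives an earlier member. So the sum of the exponent vectors over the segment has weakly decreasing coordinates. The weights $w_i$ decrease, so the same holds for the weighted sum of the exponent vectors of these $\beta_i'$. Its coordinates add up to $(d-2)b_t$. Chebyshev's sum inequality now gives
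\[
\sum_{i:\,t_i=t}w_i\,\beta_i'\cdot p(i)\ \ge\ \sum_{i:\,t_i=t}w_i\,\beta_i'\cdot p(i_t)\ \ge\ (d-2)\,b_t\,\pi_t .
\]
Thus $P\ge\sum_{t\le\tau}(d-2)(m-t+1)\,b_t\,\pi_t$.

\smallskip\noindent\emph{The sum $Q_1$.}
Let $w_i>0$ and $t_i=t+1\ge2$. Then $i>n_t$ and $s+1-i>a>n_t$. So in each of the rows $i$ and $s+1-i$, the first $t$ entries add up to at most $t\pi_t$. Thus $Q_1\le\sum_{t<\tau}2t\,b_{t+1}\,\pi_t$.

\smallskip\noindent\emph{The sum $Q_2$.}
Since $2a\le s$, the numbers $1-w_i-w_{s+1-i}$ are nonnegative, with sum $s-2a$. They vanish for $i<\lceil a\rceil$. The entries of any other row add up to at most $m\pi_\tau$. Thus $Q_2\le m(s-2a)\,\pi_\tau$.

\smallskip
Combining these estimates, and using summation by parts and \eqref{total}, we obtain
\begin{equation}\label{abel}
P-Q_1-Q_2\ \ge\ \sum_{t=1}^\tau c_t\pi_t\ =\ \sum_{t<\tau}C_t\,(\pi_t-\pi_{t+1})+\delta\pi_\tau .
\end{equation}
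If all $C_t\ge\delta$, the right side is at least $\delta\pi_1=\delta\nu$, as required.

It remains to treat the exceptional case of Lemma \ref{weights}, in which $C_1=\delta-1/4$. Here $\beta_5'=x_1^2$ and $w_5=b_3$. The part of $P$ with $t_i=3$ is therefore $6b_3\,p(5,1)$, and we bounded it below by $6b_3\pi_3$. The sum $Q_1$ contains $p(s-1,1)$ with coefficient $1$, and we bounded this term above by $\pi_1$. Now $p(s-1,1)\le p(5,1)$ and $6b_3>1/4$. So before making these estimates we may remove $\frac14p(5,1)$ from $P$ and $\frac14p(s-1,1)$ from $Q_1$. Then \eqref{abel} holds with $c_1$ raised by $1/4$ and $c_3$ lowered by $1/4$. The total is still $\delta$, and both partial sums are now at least $\delta$. \qed

\section{Proof of the main theorem}\label{proof}

\begin{proof}[Proof of Theorem \ref{main}]
If $rm=N$, then $VSP(F,r)$ is finite. So we may assume \eqref{H}. By Lemma \ref{reduction} we have to show that $A(E)>1$ for each component $E$ of $D$.

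Suppose that no summand is large along $E$. Since some $\nu_i$ is positive, \eqref{split} and Proposition \ref{smallprop} give
\[
A(E)\ge m\Big(\frac12-\frac1d\Big)>1 .
\]

Suppose that some summand is large. Propositions \ref{largeprop} and \ref{tableprop} give $h(S_{\rm la}\mid S_{\rm sm})\le-\delta\nu$, with $\nu\ge1/d$. Proposition \ref{smallprop} gives $h(S_{\rm sm})\le0$. By \eqref{split},
\[
A(E)\ge\frac{\delta}{d}=1+\frac1{4d}>1 .\qedhere
\]
\end{proof}

\begin{remark}
The proof exhibits a pluricanonical form. Let $\omega_F$ be the volume form on $\varphi^{-1}(F)$ obtained by dividing $\Omega$ by a constant volume form on $R_d$. Under \eqref{H} and for general $F$, the form $\omega_F^{\otimes2d}$ extends regularly to a smooth projective model of $VSP(F,r)$. If $m$ is even and divisible by $d$, then $\omega_F$ is itself $\Gamma$-invariant, and every component has positive geometric genus.
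\end{remark}

\end{document}
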